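\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathfrak d}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The elliptic--hyperbolic Ishimori system]{On global well-posedness of the elliptic--hyperbolic Ishimori system in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Ishimori spin system on $\R^2$ in the case where the mean field solves a wave equation. For every value of the coupling constant we prove global well-posedness, and scattering in a moving frame, for data that are small in the scale invariant space $\dot H^1$. No spatial decay, symmetry or complete integrability is assumed.
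\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the Cauchy problem
\begin{equation}\label{ish}
\begin{cases}
\p_tu=u\wedge\Delta u+b\,(\p_1\phi\,\p_1u-\p_2\phi\,\p_2u)\quad\text{on }\R\times\R^2,\\
\p_1\p_2\phi=u\cdot(\p_1u\wedge\p_2u),\\
u(0)=u_0,
\end{cases}
\end{equation}
where $u$ takes values in $\Sp^2$ and $b\in\R$. We write $z=(x,y)$, $\p_1=\p_x$, $\p_2=\p_y$, and
\[
\p_1^{-1}f=\int_{-\infty}^xf(x',y)\,dx',\qquad \p_2^{-1}f=\int_{-\infty}^yf(x,y')\,dy'.
\]
The mean field is fixed by the radiation condition $\phi=\p_1^{-1}\p_2^{-1}\big(u\cdot(\p_1u\wedge\p_2u)\big)$. A rotation by $\pi/4$ gives the customary form of the elliptic--hyperbolic Ishimori system,
\[
u_t=u\wedge\Delta u+b(\phi_xu_y+\phi_yu_x),\qquad \phi_{xx}-\phi_{yy}=-2u\cdot(u_x\wedge u_y).
\]
The scaling $u(\lambda^2t,\lambda z)$ preserves both the equation and $\|\nabla u_0\|_{L^2}$.

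For $b=0$ this is the Schr\"odinger map equation. Its global well-posedness for small data in $\dot H^1(\R^2)$ is due to Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}.

Ishimori's model \cite{Ish} has a second form, with a hyperbolic Schr\"odinger operator and an elliptic equation for $\phi$. That form was studied by Soyeur \cite{So}, Kenig, Ponce and Vega \cite{KPV}, and Kenig and Nahmod \cite{KN}. The critical norm was reached by Bejenaru, Ionescu and Kenig \cite{BIK} in the integrable case, and the recent preprint \cite{Pre} addresses the non-integrable case.

Much less is known for \eqref{ish} with $b\ne0$; see the survey of Klein and Saut \cite[Section 6.1]{KS}. Here $\p_1\phi$ is no smoother in $x$ than $\nabla u$, and it does not decay as $y\to+\infty$. The energy method therefore loses a derivative, as it does for the Davey--Stewartson systems treated by Linares and Ponce \cite{LP}. The global results that we know require small data which are analytic (Hayashi and Saut \cite{HS}) or lie in weighted Sobolev spaces (Hayashi and Naumkin \cite{HN}). We solve the small data problem at the critical regularity, for all $b$.

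For $Q\in\Sp^2$ let $H^\infty_Q$ be the set of maps $u:\R^2\to\Sp^2$ with $u-Q\in H^\infty:=\bigcap_kH^k$. The energy space is
\[
\mathcal E=\{u:\R^2\to\Sp^2:\nabla u\in L^2\},\qquad d(u,\tilde u)=\|\nabla u-\nabla\tilde u\|_{L^2}+\|u-\tilde u\|_{L^1(|z|<1)}.
\]

\begin{theorem}\label{main}
For every $b\in\R$ there is $\epsilon_0>0$ with the following properties.
\begin{enumerate}
\item If $u_0\in H^\infty_Q$ and $\|\nabla u_0\|_{L^2}<\epsilon_0$, then \eqref{ish} has a unique solution $u\in C(\R;H_Q^\infty)$. It satisfies $\sup_t\|\nabla u(t)\|_{H^k}<\infty$ for every $k$, and
\begin{equation}\label{bound}
\|\nabla u\|_{L^\infty_tL^2_z}+\|\nabla u\|_{L^4(\R^3)}\lesssim\|\nabla u_0\|_{L^2}.
\end{equation}
\item The solution map has a unique continuous extension
\[
\{u_0\in\mathcal E:\|\nabla u_0\|_{L^2}<\epsilon_0\}\longrightarrow C(\R;\mathcal E),
\]
where the target carries the topology of locally uniform convergence. The resulting maps satisfy \eqref{bound} and solve \eqref{ish} in the sense of distributions.
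\item These solutions scatter. If $\psi$ is the complex coordinate of $\nabla u$ in the frame of Section~\ref{red}, then $e^{-it\Delta}\psi(t)$ converges in $L^2$ as $t\to\pm\infty$.
\end{enumerate}
\end{theorem}

For $b=0$ we obtain a different proof of small data global existence in \cite{BIKT}. For rough data we claim uniqueness only among limits of smooth solutions.

The proof uses directional local smoothing, as does Dughayshim's work on $s$-Schr\"odinger maps \cite{D}, which builds on Ionescu and Kenig \cite{IK}. There a complex coordinate on the sphere turns the equation into a semilinear one whose derivatives are all arranged in commutators. The loss in these commutators is repaid by using directional local smoothing twice, once for the solution and once for the forcing. Our argument, set in the critical space, differs in two ways.

First, a map of small energy need not omit a point of $\Sp^2$. We therefore take the complex coordinate from a moving frame, as in \cite{CSU,KN,BIKT}. We choose the frame parallel in $y$. An exact identity then writes every derivative term as a commutator.

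Second, \cite{D} estimates the low frequency factors by a maximal function inequality, which costs regularity. We instead regard a product $f(z)g(z')$ as one wave on $\R^4$ and apply local smoothing across the hyperplane $x=x'$. For free waves this gives a bilinear estimate of the type found by Ozawa and Tsutsumi \cite{OT} and Planchon and Vega \cite{PV}. Retarded estimates between two pairs of particles go back to Iorio and O'Carroll \cite{IO}. We prove ours by the factorization of the symbol used in \cite{IK,D}. Other ways of carrying endpoint bilinear estimates beyond free waves were found recently by Bejenaru \cite{B} and Hadama \cite{Ha}; we do not use them.

\subsection*{Plan of paper}
Section~\ref{red} reduces Theorem~\ref{main} to Theorem~\ref{reduced}, which concerns a Schr\"odinger system. Section~\ref{prel} defines the resolution spaces and Section~\ref{est} contains their main estimates. Sections~\ref{comm} and~\ref{nonl} treat the commutators and the full nonlinearity. Theorem~\ref{reduced} is proved in Section~\ref{final}. One computation is left to the appendix.

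\section{Reduction to a Schr\"odinger system}\label{red}
Let $\p_0=\p_t$. Greek indices run over $0,1,2$. Latin indices run over $1,2$ and are summed when repeated. A frame along $u$ is a field $E=e+i\,u\wedge e$, where $e$ is a unit vector orthogonal to $u$. Put
\[
\psi_\alpha=\p_\alpha u\cdot E,\qquad A_\alpha=\p_\alpha e\cdot(u\wedge e),\qquad D_\alpha=\p_\alpha+iA_\alpha .
\]
Then
\begin{equation}\label{frame}
\p_\alpha u=\Re(\bar\psi_\alpha E),\qquad\p_\alpha E=-\psi_\alpha u-iA_\alpha E.
\end{equation}
We also write this as $\p_\alpha O=O\mathcal A_\alpha$, where $O=(u,e,u\wedge e)\in SO(3)$ and $\mathcal A_\alpha$ is skew. The integrability conditions of \eqref{frame} are
\begin{equation}\label{compat}
D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad\p_\alpha A_\beta-\p_\beta A_\alpha=\Im(\psi_\alpha\bar\psi_\beta).
\end{equation}
Moreover $u\cdot(\p_1u\wedge\p_2u)=\Im(\bar\psi_1\psi_2)$, and $u\wedge\Delta u$ has coordinate $iD_j\psi_j$.

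Now let $\psi=(\psi_1,\psi_2)\in H^\infty$ be arbitrary, and \emph{define}
\begin{equation}\label{defs}
\begin{gathered}
q=\Im(\bar\psi_1\psi_2),\quad A_1=\p_2^{-1}q,\quad A_2=0,\quad v_1=bA_1,\quad v_2=-b\,\p_1^{-1}q,\\
\psi_0=(iD_j+v_j)\psi_j,\qquad Z=D_1\psi_2-D_2\psi_1,\qquad m_j=\Re(\bar\psi_jZ),\\
B=-\p_1\p_2^{-1}\Re(\psi_1\bar\psi_2)+\tfrac12(|\psi_1|^2-|\psi_2|^2)+\tfrac b2A_1^2,\\
A_0=B+(2-b)\,\p_2^{-1}m_1+b\,\p_1^{-1}m_2 .
\end{gathered}
\end{equation}
If $f,g\in H^\infty$, then $\p_j^{-1}(fg)$ and all its derivatives are bounded. So the same is true of $A_\alpha$ and $v_j$. Since $[D_k,D_j]=i\Im(\psi_k\bar\psi_j)$ and $2A_1q=\p_2A_1^2$, we have
\begin{align}
D_k\psi_0&=(iD_j+v_j)D_k\psi_j+\big(\p_kv_j-\Im(\psi_k\bar\psi_j)\big)\psi_j,\label{Dk}\\
\Im(\psi_0\bar\psi_2)&=-\p_2B-m_1.\label{02}
\end{align}
For \eqref{02} use $\Re(D_1\psi_1\,\bar\psi_2)=\p_1\Re(\psi_1\bar\psi_2)-\frac12\p_2|\psi_1|^2-m_1$. The system that we solve is
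\begin{equation}\label{sys}
\cL\psi_k=\big(\p_kv_j-\Im(\psi_k\bar\psi_j)\big)\psi_j,\qquad\cL:=D_0-(iD_j+v_j)D_j .
\end{equation}
The terms $m_j$ in $A_0$ vanish when $\psi$ comes from a map. They are included to make Lemma~\ref{structure} true for all $\psi$.

Define
\begin{align*}
H_1(f_1,f_2,f_3)&=\p_1f_1\;\p_2^{-1}(f_2\bar f_3)-f_1\,\p_2^{-1}(\p_1f_2\;\bar f_3),\\
K_1(f_1,f_2,f_3)&=f_1\,\p_1\p_2^{-1}(f_2\bar f_3),
\end{align*}
and define $H_2,K_2$ by exchanging $x$ and $y$. We call \emph{admissible} the expressions
\[
H_j,\qquad K_j,\qquad f_1f_2\bar f_3,\qquad f_1\,\p_2^{-1}(f_2\bar f_3)\,\p_2^{-1}(f_4\bar f_5).
\]
They are continuous on $H^\infty$ and commute with translations. Let $L=i\p_t+\Delta$.

\begin{lemma}\label{structure}
The function $i\cL f-Lf$ is a fixed linear combination of admissible expressions whose first argument is $f$ and whose other arguments are $\psi_1$ or $\psi_2$. Consequently \eqref{sys} has the form $L\psi=\mathcal N(\psi)$, where $\mathcal N$ is a linear combination of admissible expressions.
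\end{lemma}
\begin{proof}
Expanding the covariant derivatives,
\[
\cL=\p_t-i\Delta+iA_0+(2-b)A_1\p_1+b(\p_1^{-1}q)\p_2+(\p_1A_1)+i(1-b)A_1^2 .
\]
The definition of $Z$ gives
\begin{align*}
\bar\psi_1\p_1\psi_2-\bar\psi_2\p_1\psi_1&=2\Re(\bar\psi_1\p_1\psi_2)-\p_1(\psi_1\bar\psi_2)=2m_1+\p_2(|\psi_1|^2+A_1^2)-\p_1(\psi_1\bar\psi_2),\\
\bar\psi_1\p_2\psi_2-\bar\psi_2\p_2\psi_1&=\p_2(\psi_2\bar\psi_1)-2\Re(\bar\psi_2\p_2\psi_1)=2m_2-\p_1|\psi_2|^2+\p_2(\psi_2\bar\psi_1).
\end{align*}
Since $2iq=\psi_2\bar\psi_1-\psi_1\bar\psi_2$, it follows that
\begin{align*}
2iA_1\p_1f&=H_1(f,\psi_2,\psi_1)-H_1(f,\psi_1,\psi_2)-K_1(f,\psi_1,\psi_2)+(|\psi_1|^2+A_1^2+2\p_2^{-1}m_1)f,\\
2i(\p_1^{-1}q)\p_2f&=H_2(f,\psi_2,\psi_1)-H_2(f,\psi_1,\psi_2)+K_2(f,\psi_2,\psi_1)+(2\p_1^{-1}m_2-|\psi_2|^2)f .
\end{align*}
In $\cL f$ the terms containing $m_j$ cancel against those of $iA_0f$. The remaining terms, and the right side of \eqref{sys}, are combinations of admissible expressions.
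\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{constraint}
Let $\psi\in C(I;H^\infty)$ solve \eqref{sys}. Then
\[
\cL Z=(\p_jv_j)Z+i\big(b\,\p_1\p_2^{-1}m_1+(1-b)m_2\big)\psi_2+i\big(b\,\p_2\p_1^{-1}m_2+(1-b)m_1\big)\psi_1 .
\]
If $Z\equiv0$, then all the identities \eqref{compat} hold.
\end{lemma}

Put
\[
\|f\|_W=\|f\|_{L^\infty_tL^2_z}+\|f\|_{L^4_{t,z}}+\|f\|_{L^4_tL^\infty_xL^2_y}+\|f\|_{L^4_tL^\infty_yL^2_x}.
\]
By Cauchy--Schwarz,
\begin{equation}\label{Linf}
\|\p_j^{-1}(f\bar g)\|_{L^2_tL^\infty_z}\le\|f\|_W\|g\|_W .
\end{equation}

\begin{theorem}\label{reduced}
There is $\epsilon_1>0$ such that for every $\psi^{\rm in}\in H^\infty$ with $\|\psi^{\rm in}\|_{L^2}\le\epsilon_1$, the system \eqref{sys} has a solution $\psi\in C(\R;H^\infty)$ with $\psi(0)=\psi^{\rm in}$. It is unique in $C(I;H^\infty)$ for every interval $I\ni0$. Moreover:
\begin{enumerate}
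\item two such solutions satisfy $\|\psi-\tilde\psi\|_W\lesssim\|\psi^{\rm in}-\tilde\psi^{\rm in}\|_{L^2}$;
\item $\sup_t\|\psi(t)\|_{H^k}<\infty$ for all $k$, and $e^{-it\Delta}\psi(t)$ converges in $L^2$ as $t\to\pm\infty$;
\item if $Z(0)=0$, then $Z\equiv0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\epsilon_0=\epsilon_1$.

\emph{Existence.} Choose any smooth frame along $u_0$. By \eqref{compat} its connection has the same curl as $(\p_2^{-1}q,0)$. Multiplying the frame by a phase, we obtain a frame $E_0$ with $A_1=\p_2^{-1}q$ and $A_2=0$, unique up to a constant phase. By \eqref{frame} and induction, all derivatives of $E_0$ are bounded. Hence $\psi^{\rm in}=\nabla u_0\cdot E_0\in H^\infty$, and $Z(0)=0$.

Let $\psi$ be given by Theorem~\ref{reduced}. By Lemma~\ref{constraint} and the Frobenius theorem, \eqref{frame} has a global solution with $(u,E)(0)=(u_0,E_0)$. The definition of $\psi_0$ says that $u$ solves \eqref{ish}. The derivatives of $E$ are again bounded, and $\psi_\alpha\in C(\R;H^\infty)$. Thus $u\in C(\R;H^\infty_Q)$. The bounds in (1) follow from those for $\psi$, because $|\nabla u|=|\psi|$.

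\emph{Uniqueness.} Let $u\in C(I;H^\infty_Q)$ be any solution. The function $-\p_2^{-1}\Im(\psi_0\bar\psi_2)$ does not depend on the frame. Take it as $A_0$, and evolve $E_0$ in time by \eqref{frame}. Then \eqref{compat} gives $\p_tA_2=0$ and $\p_2A_1=q$. It also gives $\p_tA_1=\p_1A_0+\Im(\psi_0\bar\psi_1)$, which tends to $0$ as $y\to-\infty$. So $A_2=0$ and $A_1=\p_2^{-1}q$. Since $Z=0$, \eqref{02} gives $A_0=B$, and \eqref{Dk} gives \eqref{sys}. Hence $\psi$ is the solution in Theorem~\ref{reduced}, and it determines $u$ through \eqref{frame}.

\emph{Rough data.} Stereographic projection of the domain identifies $\mathcal E$ with $H^1(\Sp^2;\Sp^2)$. Smooth maps are dense there \cite{SU}, and a smooth map can be made constant near a point at small cost in $H^1$. So $\bigcup_QH_Q^\infty$ is dense in $\mathcal E$. Let $u_0^n$ and $\tilde u_0^n$ be two sequences of such data converging to $u_0$. The continuous extension exists once we show, for every $T$ and along some subsequence, that
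\begin{equation}\label{cauchy}
\sup_{|t|\le T}d(u^n(t),\tilde u^n(t))\to0 .
\end{equation}

At $t=0$ the densities $q^n$ converge in $L^1$, so $A_1^n$ converges in $L^1_xL^\infty_y$. By \eqref{frame} and Rellich's theorem we may assume that $E_0^n\to E_0$ and $\tilde E_0^n\to\tilde E_0$ almost everywhere. Both limits are frames along $u_0$ and solve \eqref{frame} with the same $A_j$. Hence $E_0\cdot\overline{\tilde E_0}$ is constant. After multiplying $\tilde E^n_0$ by a constant phase, $E_0=\tilde E_0$. Then $\psi^n(0)$ and $\tilde\psi^n(0)$ have the same limit in $L^2$. By Theorem~\ref{reduced}, $\psi^n$ and $\tilde\psi^n$ have a common limit $\psi$ in $W$.

The matrix $R^n=O^n(\tilde O^n)^{\top}$ satisfies
\[
\p_\alpha R^n=O^n(\mathcal A_\alpha^n-\tilde{\mathcal A}_\alpha^n)(\tilde O^n)^{\top}.
\]
In particular $\nabla R^n\to0$ in $L^\infty_tL^1_{\rm loc}$. By \eqref{defs}, $\mathcal A_0=\p_j\mathcal C_j+\mathcal C_0$. Here $\mathcal C_1,\mathcal C_2$ are real linear, and $\mathcal C_0$ is quadratic, in the quantities $\psi_k$ and $\p_l^{-1}(\psi_k\bar\psi_{k'})$. By \eqref{Linf} these quantities converge in $L^2_{\rm loc}(\R^3)$, and so do $\mathcal A_1,\mathcal A_2$. An integration by parts now shows that $\frac d{dt}\int\chi R^n\,dz\to0$ in $L^1(-T,T)$ for each $\chi\in C_c^\infty(\R^2)$. Since $R^n(0)$ tends to the identity, Poincar\'e's inequality gives $O^n-\tilde O^n\to0$ in $C([-T,T];L^1_{\rm loc})$. Finally, $\nabla u^n=\Re(\bar\psi^nE^n)$ and $\{\psi(t):|t|\le T\}$ is compact in $L^2$. This proves \eqref{cauchy}.

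The same argument shows that the frames $E^n$ converge, so $\psi$ is the coordinate of $\nabla u$ in the limit frame. By \eqref{Linf} we can pass to the limit in $\p_tu=\p_j(u\wedge\p_ju)+v_j\p_ju$. The bound \eqref{bound} and scattering are preserved under convergence in $W$.
\end{proof}

\section{Preliminaries}\label{prel}
\subsection*{Notation}
We write $U(t)=e^{it\Delta}$ and $\cJ f=-i\int_0^tU(t-s)f(s)\,ds$ in every dimension, so that $L\cJ f=f$. Inner products are linear in the first variable. Functions are defined for $t\in[0,T)$ and extended by zero. \emph{No constant depends on $T$.} The letters $\lambda,\mu,\kappa,M$ denote elements of $2^{\mathbb Z}$.

\subsection*{Frequency projections}
Fix an even $\rho_0\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and let $\rho(r)=\rho_0(r)-\rho_0(2r)$. If $\zeta=(\xi,\eta)$ is the spatial frequency, the modulation is $\tau+|\zeta|^2$. Let $Q_{\le M}$ have symbol $\rho_0((\tau+|\zeta|^2)/M)$, and let $Q_{>M}=1-Q_{\le M}$.

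For a function $F(z,z')$ of two planar variables put
\begin{gather*}
\dd=\tfrac1{2i}(\p_x-\p_{x'}),\qquad \tr F(x,y,y')=F(x,y,x,y'),\\
P_\lambda=\rho(\dd/\lambda),\qquad P'_\lambda=\lambda^{-1}\dd P_\lambda,\qquad P_{\le\lambda}=\rho_0(\dd/\lambda).
\end{gather*}
Each of these three projections is an average of the translations $(x,x')\mapsto(x+s,x'-s)$ against a kernel of mass $O(1)$. Bernstein's inequality gives $\|\tr P_\lambda F\|_{L^2}\lesssim\lambda^{1/2}\|F\|_{L^2}$, and likewise for $P'_\lambda$ and $P_{\le\lambda}$.

\subsection{Definition of the spaces}
A $U^p$ atom is a function $\sum_k1_{[t_k,t_{k+1})}U(t)\phi_k$ with $\sum_k\|\phi_k\|_{L^2}^p\le1$, and $U^p$ is the associated atomic space. The space $V^2$ consists of the right continuous $f$ for which $U(-t)f$ has finite $2$-variation in $L^2$. We use the following facts from \cite[Section 2]{HHK}:
\begin{gather}
U^2\subset V^2\subset U^p\quad(p>2),\qquad\|Q_{>M}f\|_{L^2}\lesssim M^{-1/2}\|f\|_{V^2},\label{V1}\\
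\|\cJ f\|_{U^2}\lesssim\sup_{\|g\|_{V^2}\le1}\Big|\int_0^T\langle f,g\rangle\,dt\Big|\qquad\text{for }f\in L^1_tL^2_z.\label{V2}
\end{gather}
The Strichartz estimates in dimension two, and in dimension one with values in a Hilbert space, give
\begin{equation}\label{Str}
\|f\|_W\lesssim\|f\|_{U^4}\lesssim\|f\|_{V^2}.
\end{equation}

Let $\cS F$ consist of the sequences $(\lambda^{1/2}\tr P_\lambda F)_\lambda$ and $(\lambda^{1/2}\tr P'_\lambda F)_\lambda$, together with the two sequences obtained by exchanging the roles of $x$ and $y$. We measure $\cS F$ in $\ell^2_\lambda L^2(\R^3)$, and write $\|\cdot\|_2$ for the norm that also includes $L^2_t$.

Let $a$ be the symbol of $\dd$. The symbol of $-\Delta$ on $\R^4$ is $2a^2$ plus a function of the frequencies that survive the trace. So Plancherel's theorem in $t$ and the change of variable $a\mapsto a^2$ give local smoothing and its dual:
\begin{equation}\label{free}
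\|\cS U(t)F\|_2\lesssim\|F\|_{L^2},\qquad\|\cJ\cS^*g\|_{L^\infty_tL^2}\lesssim\|g\|_2 .
\end{equation}
We call $g$ \emph{truncated} if its components vanish for large $\lambda$. In that case $\cS^*g\in L^2_tL^2$. For other $g$, we define $\cJ\cS^*g$ by continuity.

Let $\mathcal H$ be a separable Hilbert space. A \emph{pair wave} is an $\mathcal H$-valued function
\[
\Psi(t,z,z')=U(t)\Psi_0+\cJ\cS^*g,\qquad\|\Psi\|_*^2:=\|\Psi_0\|_{L^2}^2+\|g\|_2^2 .
\]
Here $(\Psi_0,g)$ is regarded as part of $\Psi$. The space $Y$ consists of the functions
\begin{equation}\label{Y}
f(t,z)=\int_{\R^2}\langle\Psi(t,z,z'),\Phi(t,z')\rangle_{\mathcal H}\,dz',
\end{equation}
where $\mathcal H$ is arbitrary, $\Psi$ is a pair wave, and $\Phi\in L^\infty_tL^2(\R^2;\mathcal H)$. No equation is imposed on $\Phi$. The norm $\|f\|_Y$ is the infimum of $\|\Psi\|_*\|\Phi\|_{L^\infty_tL^2}$ over all representations \eqref{Y}. Our resolution space is
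\[
X=Y\cap V^2.
\]

\begin{lemma}\label{emb}
The space $Y$ is a Banach space and $U^2\subset Y\subset L^\infty_tL^2_z$. In particular,
\begin{equation}\label{energy}
\|f\|_X\lesssim\|f(0)\|_{L^2}+\|Lf\|_{L^1_tL^2_z}.
\end{equation}
\end{lemma}
\begin{proof}
The second inclusion follows from \eqref{free}. Given representations of $f_1,f_2,\dots$, rescale them so that $\|\Psi_n\|_*=\|\Phi_n\|_{L^\infty L^2}$ and take their direct sum. This shows $\|\sum f_n\|_Y\le\sum\|f_n\|_Y$, so $Y$ is a Banach space. To represent a $U^2$ atom, fix a unit vector $\phi\in L^2(\R^2)$ and take
\[
\mathcal H=\ell^2,\qquad\Psi=\big(U(t)\phi_k\otimes U(t)\phi\big)_k,\qquad\Phi=\big(1_{[t_k,t_{k+1})}U(t)\phi\big)_k .
\]
Now \eqref{energy} follows from \eqref{V1} and \eqref{V2}.
\end{proof}

\section{Main estimates for the resolution spaces}\label{est}
\subsection{Local smoothing}
For a function of several planar variables, $\cS_{ij}$ denotes $\cS$ acting on the pair $(z_i,z_j)$.

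\begin{lemma}\label{double}
If the pairs $\{i,j\}$ and $\{k,l\}$ have exactly one index in common, then
\[
\|\cS_{ij}\cJ\cS_{kl}^*g\|_2\lesssim\|g\|_2 .
\]
The same holds for functions with values in a Hilbert space.
\end{lemma}
\begin{proof}
It suffices to treat scalar functions and one of the four sequences on each side. The two traces are taken on hyperplanes whose unit normals $\nu,\nu'$ satisfy $|\nu\cdot\nu'|\le\frac12$. Since $g$ vanishes for $t<0$, we may replace $\cJ$ by the retarded solution operator on $\R$. By density we may then assume that $g$ and a dual test function have finitely many components, with Fourier transforms in $C_c^\infty$.

Take the Fourier transform, and freeze the time frequency and the frequencies orthogonal to $\nu$ and $\nu'$. In the remaining plane let $(r,p)$ and $(r',p')$ be orthonormal coordinates whose first axes are $\nu$ and $\nu'$:
\[
r'=r\cos\vartheta+p\sin\vartheta,\qquad p'=-r\sin\vartheta+p\cos\vartheta,\qquad\sin\vartheta\ge\sqrt3/2 .
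\]
Both $(p,p')$ and $(r,r')$ are coordinates with Jacobian comparable to $1$. We must bound, from $\ell^2_\lambda L^2_p$ to $\ell^2_\mu L^2_{p'}$ and uniformly in $\omega\in\R$, the operator with kernels
\[
k_{\mu\lambda}(p',p)=\frac{\lambda^{1/2}\mu^{1/2}\rho_1(r/\lambda)\,\rho_2(r'/\mu)}{r^2+p^2-\omega-i0}.
\]
Here $\rho_1,\rho_2\in C_c^\infty(\R\setminus\{0\})$ are fixed.

On the support, $r^2+p^2\approx\max(\lambda,\mu)^2$. Unless $\omega\approx\max(\lambda,\mu)^2$, the Hilbert--Schmidt norm of $k_{\mu\lambda}$ is $O(\min(\lambda,\mu)/\max(\lambda,\mu))$. These terms are summed by Schur's test.

For the remaining terms rescale to $\omega=1$. By transposition it suffices to fix $\lambda\approx1$ and prove
\begin{equation}\label{col}
\sum_{\mu\lesssim1}\|k_{\mu\lambda}g\|_{L^2}^2\lesssim\|g\|_{L^2}^2 .
\end{equation}
Absorb $\lambda$ into $\rho_1$. The two signs of $r$ are treated in the same way, so assume $\operatorname{supp}\rho_1\subset[2c,1/c]$ with $c\approx1$.

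Where $1-p^2<c^2$, the denominator is at least $3c^2$. This part of the kernel has Hilbert--Schmidt norm $O(\mu)$. Elsewhere write $p=\sin\varphi$ and $N=\cos\varphi\ge c$. The values of $r'$ and $p'$ at $r=N$ are
\[
r_0'=\cos(\varphi-\vartheta),\qquad p_0'=\sin(\varphi-\vartheta).
\]
For fixed $p$ put $n(r)=\mu^{1/2}\rho_1(r)\rho_2(r'/\mu)/(r+N)$. Then
\begin{equation}\label{split}
k_{\mu\lambda}=\frac{n(N)}{r-N-i0}+\frac{n(r)-n(N)}{r-N}.
\end{equation}
We have $|n|\lesssim\mu^{1/2}$ and $|\p_rn|\lesssim\mu^{-1/2}$. If $n(r)\neq n(N)$, then $|r_0'|\lesssim\mu+|r-N|$. So the second term in \eqref{split} is $O\big(\mu^{1/2}/(\mu+|r_0'|+|r-N|)\big)$. The square of its Hilbert--Schmidt norm is at most a constant times
\[
\int_{-\pi/2}^{\pi/2}\frac{\mu\,d\varphi}{\mu+|\cos(\varphi-\vartheta)|}\lesssim\mu^{1/2},
\]
which is summable over $\mu\lesssim1$.

For the first term, note that $r-N=-(p'-p_0')/\sin\vartheta$. Up to a constant, this term applies a Riesz projection to the image of the measure $n(N)g(p)\,dp$ under the map $p\mapsto p_0'$. This map is at most two to one. Its derivative is $r_0'/N$, which has size $\mu$ where $n(N)\ne0$. The squared $L^2$ norm of the result is therefore at most $C\int_{|r_0'|\approx\mu}|g|^2\,dp$. Summing in $\mu$ proves \eqref{col}.
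\end{proof}

\begin{lemma}\label{bilinear}
We have $\|\cS(f_1\otimes f_2)\|_2\lesssim\|f_1\|_Y\|f_2\|_Y$.
\end{lemma}
\begin{proof}
Represent $f_j$ by $(\Psi_j,\Phi_j)$, and let $g_j$ be the source of $\Psi_j$. The function $\Xi=\Psi_1(z_1,z_3)\otimes\Psi_2(z_2,z_4)$ satisfies
\[
\Xi=U(t)\Xi(0)+\cJ\cS_{13}^*(g_1\otimes\Psi_2)+\cJ\cS_{24}^*(\Psi_1\otimes g_2).
\]
This is the product rule for truncated $g_j$, and it follows in general by approximation. By \eqref{free}, both sources have norm $O(\|\Psi_1\|_*\|\Psi_2\|_*)$. So \eqref{free} and Lemma~\ref{double} give $\|\cS_{12}\Xi\|_2\lesssim\|\Psi_1\|_*\|\Psi_2\|_*$. At each time, $\cS(f_1\otimes f_2)$ is the inner product of $\cS_{12}\Xi$ with $\Phi_1\otimes\Phi_2$ in the variables $z_3,z_4$. Cauchy--Schwarz finishes the proof.
\end{proof}

\begin{lemma}\label{duhamel}
Let $g$ be truncated and $f\in Y$, and put $w(t,z)=\int(\cS^*g)(t,z,z')\,\overline{f(t,z')}\,dz'$. Then
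\[
\|\cJ w\|_X\lesssim\|g\|_2\|f\|_Y .
\]
\end{lemma}
\begin{proof}
For an interval $I$ and $\phi\in L^2$, Lemmas~\ref{emb} and~\ref{bilinear} give
\[
\Big|\int_I\langle w,U(t)\phi\rangle\,dt\Big|=\Big|\int_I\langle g,\cS(U(t)\phi\otimes f)\rangle\,dt\Big|\lesssim\|1_Ig\|_2\|\phi\|_{L^2}\|f\|_Y .
\]
Squaring and summing over a partition gives the $V^2$ bound.

For the $Y$ bound, represent $f(z_1)$ by $\Psi(z_1,z_2)$ and $\Phi(z_2)$, and let $g'$ be the source of $\Psi$. Normalize $\|\Phi\|_{L^\infty L^2}=1$. Define
\[
\Theta(t,z_0,z_1,z_2)=\cJ\cS_{01}^*(g\otimes\Phi).
\]
Let $[\cdot,\cdot]$ denote the inner product in all variables except $t$ and $z_0$. Then $w=[L\Theta,\Psi]$. Since the Laplacian in $(z_1,z_2)$ is self-adjoint, $L[\Theta,\Psi]=[L\Theta,\Psi]-[\Theta,L\Psi]$. Hence
\begin{equation}\label{parts}
\cJ w=[\Theta,\Psi]+\cJ[\cS_{12}\Theta,g'] .
\end{equation}
Again this is first obtained for truncated $g'$ and then by approximation.

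By Lemma~\ref{double}, $\|[\cS_{12}\Theta,g']\|_{L^1_tL^2}\lesssim\|g\|_2\|g'\|_2$. So \eqref{energy} bounds the last term of \eqref{parts}. For the first term take $\mathcal H'=L^2_{z_2}(\mathcal H)$. The function $e^{-it\Delta_{z_2}}\Theta$ is an $\mathcal H'$-valued pair wave in $(z_0,z_1)$. Its source is $g\otimes e^{-it\Delta_{z_2}}\Phi$, of norm at most $\|g\|_2$. Thus
\[
[\Theta,\Psi]=[e^{-it\Delta_{z_2}}\Theta,\,e^{-it\Delta_{z_2}}\Psi]
\]
is a representation of the form \eqref{Y}, and $\|[\Theta,\Psi]\|_Y\lesssim\|g\|_2\|\Psi\|_*$.
\end{proof}

\subsection{Refined Strichartz estimates}
For a dyadic interval $J\subset\R$, let $f_J$ be the Fourier projection of $f$ to $\xi\in J$. Write $|f|_y=\|f(t,x,\cdot)\|_{L^2_y}$. The next lemma is a variant of the refinements in \cite{BV}.

\begin{lemma}\label{refined}
For each $f\in V^2$ there are numbers $c_J(f)\ge0$, indexed by the dyadic intervals of all lengths, such that $\|c_J(f)\|_{\ell^{8/3}}\lesssim\|f\|_{V^2}$ and
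\begin{align}
\big\||f_J|_y\big\|_{L^8_{t,x}}&\lesssim|J|^{1/8}c_J(f),\label{r1}\\
\big\||Q_{>M}f_J|_y\big\|_{L^{8/3}_{t,x}}&\lesssim M^{-3/8}|J|^{1/8}c_J(f),\label{r2}\\
\big\||f_J|_y\,|g_{J'}|_y\big\|_{L^{8/3}_{t,x}}&\lesssim|J|^{-1/8}c_J(f)c_{J'}(g)\quad\text{if }|J|=|J'|\le\operatorname{dist}(J,J').\label{r3}
\end{align}
These bounds hold with the same numbers if the functions on the left are translated in $x$ or acted on by some $Q_{\le M'}$.
\end{lemma}
\begin{proof}
For $\phi\in L^2$ put $c_J(\phi)=|J|^{-1/8}\|\hat\phi\|_{L^{8/5}_\xi(J;L^2_\eta)}$. Let $G(\xi)=\|\hat\phi(\xi,\cdot)\|_{L^2}^{8/5}$, normalized so that $\|G\|_{L^{5/4}}=1$, and let $G^*$ be its maximal function. If $\xi\in J$, then $\int_JG\le\min(|J|G^*(\xi),|J|^{1/5})$. Hence
\[
\sum_Jc_J(\phi)^{8/3}=\int G(\xi)\sum_{J\ni\xi}|J|^{-1/3}\Big(\int_JG\Big)^{2/3}d\xi\lesssim\int G\,(G^*)^{1/4}\,d\xi\lesssim1 .
\]
So $\|c_J(\phi)\|_{\ell^{8/3}}\lesssim\|\phi\|_{L^2}$.

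For free waves, \eqref{r1} follows by interpolating the one dimensional bounds $L^2_\xi\to L^6_{t,x}$ and $L^1_\xi\to L^\infty_{t,x}$, with values in $L^2_y$. For \eqref{r3}, the map $(\xi,\xi')\mapsto(\xi+\xi',\xi^2+\xi'^2)$ is injective on $J\times J'$, with Jacobian at least $|J|$. The Hausdorff--Young inequality with values in $L^2_{y,y'}$ gives the bound $|J|^{-3/8}|J|^{1/4}c_Jc_{J'}$.

For a $U^{8/3}$ atom put $c_J=(\sum_kc_J(\phi_k)^{8/3})^{3/8}$. Then \eqref{r1} and \eqref{r3} follow by summing over the time intervals. The step function $\tilde f=U(-t)f$ satisfies
\[
\int c_J\big(\tilde f(t)-\tilde f(t-s)\big)^{8/3}dt\lesssim|s|\,c_J^{8/3}.
\]
Since $U(-t)Q_{>M}f$ is an average of these differences at scale $|s|\approx M^{-1}$, Hausdorff--Young in $x$ gives \eqref{r2}.

For general $f$, use \eqref{V1} to fix a decomposition $f=\sum\theta_nf_n$ into $U^{8/3}$ atoms with $\sum|\theta_n|\lesssim\|f\|_{V^2}$. Set $c_J(f)=\sum|\theta_n|c_J(f_n)$. The last assertion holds because translations in $x$, and time translations of $\tilde f$, do not change the numbers $c_J(\phi_k)$.
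\end{proof}

\section{Commutator estimates in resolution spaces}\label{comm}
Let $h$ denote multiplication by $1_{y>y'}$. Given $f_1,\dots,f_4$, put
\[
F=f_1\otimes f_2,\qquad G=f_4\otimes f_3,\qquad\cB(F,G)=\langle h\tr\dd F,\tr G\rangle_{L^2(t,x,y,y')}.
\]
For smooth functions, the definition of $H_1$ and an integration by parts in $x$ give
\begin{equation}\label{forms}
\langle H_1(f_1,f_2,f_3),f_4\rangle=2i\,\cB(F,G),\qquad\langle K_1(f_1,f_2,f_3),f_4\rangle=-i\,\cB(F,G)+i\,\overline{\cB(G,F)}.
\end{equation}
So only the relative derivative $\dd$ occurs. Let $\cB_\kappa(F,G)=\cB(P_{\le\kappa}F,P_{\le\kappa}G)$.

\begin{proposition}\label{decomp}
For $f_1,\dots,f_4\in V^2$ we have
\[
\cB_\kappa(F,G)=\langle\cS F,\;\mathcal M\cS G+\mathcal WG\rangle+\mathcal R(F,G),
\]
where $\mathcal M$ and $\mathcal W$ are linear operators that involve only components of index at most $\kappa$. Uniformly in $\kappa$,
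\[
\|\mathcal Mg\|_2\lesssim\|g\|_2,\qquad\|\mathcal WG\|_2\lesssim\|f_3\|_{V^2}\|f_4\|_{V^2},\qquad|\mathcal R(F,G)|\lesssim\prod_{j=1}^4\|f_j\|_{V^2}.
\]
\end{proposition}
\begin{proof}
By Bernstein's inequality, the expansion
\[
\cB_\kappa(F,G)=\sum_{\lambda,\mu\le\kappa}\lambda\,\langle h\tr P'_\lambda F,\tr P_\mu G\rangle
\]
converges absolutely.

\textbf{Case 1:} $\mu>\lambda/32$. The term equals $(\lambda/\mu)^{1/2}\langle h\,\lambda^{1/2}\tr P'_\lambda F,\mu^{1/2}\tr P_\mu G\rangle$. By Schur's test these terms contribute a bounded operator to $\mathcal M$.

Assume from now on that $\mu\le\lambda/32$. Let $(a,\alpha)$ be the relative frequency of $F$, that is, half the frequency of $f_1$ minus half that of $f_2$. Let $(a',\alpha')$ be the relative frequency of $G$. The pairing forces $F$ and $G$ to have the same time frequency $\tau$ and the same total spatial frequency $\ell\in\R^2$. If $\sigma_j$ is the modulation of $f_j$, then
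\begin{equation}\label{res}
\sigma_1+\sigma_2=\tau+\tfrac12|\ell|^2+2\alpha^2+2a^2,\qquad\sigma_3+\sigma_4=\tau+\tfrac12|\ell|^2+2\alpha'^2+2a'^2 .
\end{equation}
The operator $h$ has a kernel $\hat h(\alpha'-\alpha)$, of size $|\alpha'-\alpha|^{-1}$ off the diagonal. Fix $\chi\in C_c^\infty((\frac1{16},16))$ equal to $1$ on $[\frac18,8]$. Let $\Gamma_\lambda$ be the operator with kernel
\[
\hat h(\alpha'-\alpha)\,\chi\big((\alpha'^2-\alpha^2)/\lambda^2\big).
\]
It is an average of the operators $e^{is\alpha'^2}he^{-is\alpha^2}$, so it is uniformly bounded on $L^2_{y,y'}$. We split $h=(h-\Gamma_\lambda)+\Gamma_\lambda$.

\textbf{Case 2:} the part $h-\Gamma_\lambda$. Define
\[
\mathcal R(F,G)=\sum_{\lambda\le\kappa}\lambda\,\langle(h-\Gamma_\lambda)\tr P'_\lambda F,\tr P_{\le\lambda/32}G\rangle .
\]
Here $\lambda/2\le|a|\le2\lambda$, $|a'|\le\lambda/16$, and $\alpha'^2-\alpha^2\notin(\lambda^2/8,8\lambda^2)$. By \eqref{res},
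\[
|\sigma_1+\sigma_2-\sigma_3-\sigma_4|\ge2\lambda^2/9 .
\]
Hence the term vanishes if $Q_{\le M}$, with $M=\lambda^2/64$, is applied to all four functions. It is therefore a sum of four terms in which one function carries $Q_{>M}$ and the others carry $Q_{\le M}$ or nothing.

Decompose each $f_j$ over dyadic intervals $J_j$ of length $\lambda/64$. In a nonzero term the four intervals lie within $O(\lambda)$ of one another. Moreover each of $J_1,J_2$ is at distance at least $\lambda/64$ from each of $J_3,J_4$. So any three of the intervals include a separated pair.

Suppose that $f_1$ carries $Q_{>M}$; the other cases are the same. Write $P'_\lambda$ and $P_{\le\lambda/32}$ as averages of translations, and use the boundedness of $h-\Gamma_\lambda$ at each $(t,x)$. H\"older's inequality with $\frac12+\frac38+\frac18=1$, together with \eqref{V1}, \eqref{r3} and \eqref{r1}, bounds the term by a constant times
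\[
\lambda M^{-1/2}\|f_1\|_{V^2}\,c_{J_2}(f_2)\,c_{J_3}(f_3)\,c_{J_4}(f_4).
\]
Here $\lambda M^{-1/2}=8$. Over all scales, each dyadic interval occurs in $O(1)$ quadruples. Since $\ell^{8/3}\subset\ell^3$, the sum is $O(\prod\|f_j\|_{V^2})$.

\textbf{Case 3:} the part $\Gamma_\lambda$. These terms are $\langle\lambda^{1/2}\tr P'_\lambda F,\lambda^{1/2}\Gamma_\lambda^*\tr P_\mu G\rangle$. Let $\Pi_M$ be the Fourier projection of a trace to the set $|\tau+\frac12|\ell|^2+2\alpha'^2|\le M$. We claim that
\begin{equation}\label{gain}
\|\Gamma_\lambda^*\Pi_M\|_{L^2\to L^2}\lesssim\min(1,M^{1/2}/\lambda).
\end{equation}
On the support of the kernel we have $|\alpha|<|\alpha'|$, and so $|\alpha'-\alpha|\ge\lambda^2/(32|\alpha'|)$. For fixed $(\tau,\ell)$, the squared Hilbert--Schmidt norm is thus at most $C\lambda^{-2}\int|\alpha'|\,d\alpha'$. The integral is over a set on which $\alpha'^2$ ranges in an interval of length $M$. This proves \eqref{gain}.

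Let $M_\mu=64\mu^2$. By \eqref{gain},
\[
\|\lambda^{1/2}\Gamma_\lambda^*\Pi_{M_\mu}\tr P_\mu G\|_{L^2}\lesssim(\mu/\lambda)^{1/2}\,\|\mu^{1/2}\tr P_\mu G\|_{L^2}.
\]
By Schur's test these terms also contribute a bounded operator to $\mathcal M$. What is left defines $\mathcal W$:
\[
(\mathcal WG)_\lambda=\sum_{\mu\le\lambda/32}\lambda^{1/2}\Gamma_\lambda^*(1-\Pi_{M_\mu})\tr P_\mu G,\qquad\lambda\le\kappa .
\]

Let $M\ge M_\mu$. Then $2a'^2\le M/8$ on the support of $P_\mu$. By \eqref{res}, $(1-\Pi_M)\tr P_\mu G$ vanishes if both $f_3$ and $f_4$ carry $Q_{\le M/8}$. So we may assume that one of them carries $Q_{>M/8}$. Decompose $f_3$ and $f_4$ over dyadic intervals $J,J'$ of length $\mu$. Only pairs with $\operatorname{dist}(J,J')\le4\mu$ contribute. Their traces are almost orthogonal, since they have $x$-frequency in $J+J'$. By \eqref{r1} and \eqref{r2},
\[
\|(1-\Pi_M)\tr P_\mu G\|_{L^2}\lesssim M^{-3/8}\mu^{1/4}d_\mu,\qquad d_\mu^2:=\sum_{J,J'}c_J(f_3)^2c_{J'}(f_4)^2,
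\]
where the sum is over these pairs. Since $\ell^{8/3}\subset\ell^4$, we have $\|d\|_{\ell^2}\lesssim\|f_3\|_{V^2}\|f_4\|_{V^2}$. Now write $1-\Pi_{M_\mu}=\sum_{M\ge M_\mu}\Pi_{2M}(1-\Pi_M)$ and use \eqref{gain}:
\[
\|(\mathcal WG)_\lambda\|_{L^2}\lesssim\sum_{\mu\le\lambda}\lambda^{1/2}\mu^{1/4}d_\mu\sum_M\min(1,M^{1/2}/\lambda)M^{-3/8}\lesssim\sum_{\mu\le\lambda}(\mu/\lambda)^{1/4}d_\mu .
\]
Schur's test gives the bound for $\mathcal W$.
\end{proof}

\section{Nonlinear estimates}\label{nonl}
\begin{theorem}\label{multi}
Let $\mathcal T$ be an admissible expression, with arguments $f_j\in X\cap C([0,T];H^\infty)$. Then
\[
\|\cJ\mathcal T\|_X\lesssim\prod_j\|f_j\|_X .
\]
\end{theorem}
\begin{proof}
For $f_1f_2\bar f_3$, use \eqref{V2}, the $L^4$ bound in \eqref{Str}, and Lemma~\ref{emb}. The quintic expression is bounded in $L^1_tL^2_z$ by \eqref{Linf} and \eqref{Str}, so \eqref{energy} applies. The space $X$ is symmetric in $x$ and $y$. It therefore remains to treat $\mathcal T=H_1$ and $\mathcal T=K_1$.

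Define $\mathcal T_\kappa\in L^\infty_tL^2_z$ by replacing $\cB$ with $\cB_\kappa$ in \eqref{forms}. The operator $P_{\le\kappa}$ is an approximate identity made of translations. Hence $\mathcal T_\kappa$ is an average of translates of $\mathcal T$, evaluated on translates of the $f_j$. Since the $f_j$ are smooth, $\mathcal T_\kappa\to\mathcal T$ in $L^1_tL^2_z$. By \eqref{energy} it suffices to estimate $\mathcal T_\kappa$ uniformly in $\kappa$.

Let $\Lambda=\|f_1\|_X\|f_2\|_X\|f_3\|_X$ and $f_4\in V^2$. By Lemma~\ref{bilinear}, $\|\cS F\|_2\lesssim\|f_1\|_X\|f_2\|_X$. Apply Proposition~\ref{decomp} in both orders:
\begin{align*}
\cB_\kappa(F,G)&=\langle\mathcal M^*\cS F,\cS G\rangle+O(\Lambda\|f_4\|_{V^2}),\\
\overline{\cB_\kappa(G,F)}&=\langle\mathcal M\cS F+\mathcal WF,\cS G\rangle+O(\Lambda\|f_4\|_{V^2}).
\end{align*}
So there is a truncated $g$, independent of $f_4$, with $\|g\|_2\lesssim\|f_1\|_X\|f_2\|_X$ and
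\[
\langle\mathcal T_\kappa,f_4\rangle=\langle g,\cS(f_4\otimes f_3)\rangle+O(\Lambda\|f_4\|_{V^2}).
\]
We may restrict $g$ to $[0,T)$. The first term on the right equals $\langle w,f_4\rangle$, where $w=\int(\cS^*g)\,\overline{f_3(z')}\,dz'$. Lemma~\ref{duhamel} gives $\|\cJ w\|_X\lesssim\Lambda$. By \eqref{V2} and Lemma~\ref{emb}, $\|\cJ(\mathcal T_\kappa-w)\|_X\lesssim\Lambda$ as well.
\end{proof}

\section{Proof of Theorem~\ref{reduced}}\label{final}
The class of admissible expressions is preserved by complex conjugation. So negative times are handled in the same way as positive times, and we work on $[0,T)$. By Theorem~\ref{multi} there is $\delta>0$ such that
\begin{equation}\label{contr}
\|\cJ(\mathcal N(f)-\mathcal N(\tilde f))\|_X\le\tfrac12\|f-\tilde f\|_X
\end{equation}
whenever $f,\tilde f\in C([0,T];H^\infty)$ have $X$ norm at most $\delta$.

Let $\epsilon_1\ll\delta$, and define
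\[
\psi^{(0)}=0,\qquad\psi^{(n+1)}=U(t)\psi^{\rm in}+\cJ\mathcal N(\psi^{(n)}).
\]
Every iterate lies in $C([0,T];H^\infty)$. By \eqref{contr}, $\|\psi^{(n)}\|_X\lesssim\|\psi^{\rm in}\|_{L^2}$, and the differences of consecutive iterates decay geometrically in $X$.

Apply a spatial derivative $\p^\beta$ and use the Leibniz rule. The terms in which all derivatives fall on one argument contribute at most $C\epsilon_1^2\|\p^\beta\psi^{(n)}\|_X$, with $C$ independent of $\beta$. The other terms contain only derivatives of lower order. By induction on $|\beta|$, the norms $\|\p^\beta\psi^{(n)}\|_X$ are bounded uniformly in $n$ and $T$. By interpolation the iterates converge in $C([0,T];H^k)$ for all $k$, and by \eqref{energy} they converge in $X$. The limit solves \eqref{sys}. The iterates do not depend on $T$, so the solution is global, and
\begin{equation}\label{small}
\|\psi\|_X\lesssim\|\psi^{\rm in}\|_{L^2}\quad\text{for all }T.
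\end{equation}

Statement (1) follows from \eqref{contr} and \eqref{Str}. The $H^k$ bounds in (2) were just proved. By \eqref{small}, $U(-t)\psi(t)$ has finite $2$-variation on $[0,\infty)$, so it has a limit.

For uniqueness, suppose that another solution in $C(I;H^\infty)$ agrees with $\psi$ at time $t_0$. By \eqref{energy} and \eqref{small}, both have $X$ norm at most $\delta$ on a short interval starting at $t_0$. By \eqref{contr} they agree on that interval. Hence they agree on $I$.

Finally, suppose $Z(0)=0$. By Lemmas~\ref{structure} and~\ref{constraint}, $LZ$ is a linear combination of admissible expressions in which exactly one argument is $Z$ and the others are $\psi_1$ or $\psi_2$. The norm $\|Z\|_X$ is finite by \eqref{energy}. Theorem~\ref{multi} and \eqref{small} give $\|Z\|_X\le C\epsilon_1^2\|Z\|_X$. So $Z=0$ if $\epsilon_1$ is small. This completes the proof of Theorem~\ref{reduced}, and with it that of Theorem~\ref{main}. \qed

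\appendix
\section{Propagation of the constraint}
\begin{proof}[Proof of Lemma~\ref{constraint}]
Put
\[
T_k=D_0\psi_k-D_k\psi_0,\qquad R_{\alpha\beta}=\p_\alpha A_\beta-\p_\beta A_\alpha-\Im(\psi_\alpha\bar\psi_\beta).
\]
By definition $R_{12}=0$. From \eqref{Dk} and \eqref{sys},
\[
T_1=-(iD_2+v_2)Z,\qquad T_2=(iD_1+v_1)Z .
\]
From \eqref{defs} and \eqref{02},
\[
R_{02}=-\p_2A_0+\p_2B+m_1=(b-1)m_1-b\,\p_2\p_1^{-1}m_2 .
\]
The product rule and the definition of $\psi_0$ give
\[
\p_0\Im(\psi_1\bar\psi_2)+\p_1\Im(\psi_2\bar\psi_0)+\p_2\Im(\psi_0\bar\psi_1)=\Im(T_1\bar\psi_2-T_2\bar\psi_1+Z\bar\psi_0)=-\p_jm_j .
\]
The corresponding cyclic sum for $\p_\alpha A_\beta-\p_\beta A_\alpha$ vanishes. Hence
\[
\p_2R_{01}=\p_1R_{02}+\p_jm_j=b\,\p_1m_1+(1-b)\p_2m_2 .
\]
Every term of $R_{01}=\p_tA_1-\p_1A_0-\Im(\psi_0\bar\psi_1)$ tends to zero as $y\to-\infty$; here we use $\p_1\p_1^{-1}m_2=m_2$. So
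\[
R_{01}=b\,\p_1\p_2^{-1}m_1+(1-b)m_2 .
\]
If $Z\equiv0$, then all $T_k$ and $R_{\alpha\beta}$ vanish, which is \eqref{compat}.

In general, commute $D_0$ with $D_1$ and $D_2$, and use the algebraic identity
\[
\Im(\psi_1\bar\psi_2)\psi_0+\Im(\psi_2\bar\psi_0)\psi_1+\Im(\psi_0\bar\psi_1)\psi_2=0 .
\]
This yields
\[
D_0Z=D_1T_2-D_2T_1+iR_{01}\psi_2-iR_{02}\psi_1 .
\]
Since $D_1T_2-D_2T_1=(iD_j+v_j)D_jZ+(\p_jv_j)Z$, this is the stated equation.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BV} P. B\'egout and A. Vargas, Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{B} I. Bejenaru, A new resolution space for nonlinear Schr\"odinger equations and applications, arXiv:2606.13927.
\bibitem{BIK} I. Bejenaru, A. D. Ionescu and C. E. Kenig, On the stability of certain spin models in $2+1$ dimensions, J. Geom. Anal. 21 (2011).
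\bibitem{BIKT} I. Bejenaru, A. D. Ionescu, C. E. Kenig and D. Tataru, Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces, Ann. of Math. 173 (2011).
\bibitem{CSU} N.-H. Chang, J. Shatah and K. Uhlenbeck, Schr\"odinger maps, Comm. Pure Appl. Math. 53 (2000).
\bibitem{D} A. Dughayshim, On well-posedness of the $s$-Schr\"odinger maps in the subcritical regime, arXiv preprint, December 2025.
\bibitem{HHK} M. Hadac, S. Herr and H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009); erratum, 27 (2010).
\bibitem{Ha} S. Hadama, Small-data $L^2$ theory for the intermediate NLS and the Calogero--Moser derivative NLS, arXiv:2608.01138.
\bibitem{HN} N. Hayashi and P. I. Naumkin, On the Davey--Stewartson and Ishimori systems, Math. Phys. Anal. Geom. 2 (1999).
\bibitem{HS} N. Hayashi and J.-C. Saut, Global existence of small solutions to the Davey--Stewartson and the Ishimori systems, Differential Integral Equations 8 (1995).
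\bibitem{IK} A. D. Ionescu and C. E. Kenig, Low-regularity Schr\"odinger maps, II: global well-posedness in dimensions $d\ge3$, Comm. Math. Phys. 271 (2007).
\bibitem{IO} R. J. Iorio and M. O'Carroll, Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials, Comm. Math. Phys. 27 (1972).
\bibitem{Ish} Y. Ishimori, Multi-vortex solutions of a two-dimensional nonlinear wave equation, Progr. Theoret. Phys. 72 (1984).
\bibitem{KN} C. E. Kenig and A. R. Nahmod, The Cauchy problem for the hyperbolic-elliptic Ishimori system and Schr\"odinger maps, Nonlinearity 18 (2005).
\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, On the initial value problem for the Ishimori system, Ann. Henri Poincar\'e 1 (2000).
\bibitem{KS} C. Klein and J.-C. Saut, IST versus PDE, a comparative study, arXiv:1409.2020.
\bibitem{LP} F. Linares and G. Ponce, On the Davey--Stewartson systems, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).
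\bibitem{OT} T. Ozawa and Y. Tsutsumi, Space-time estimates for null gauge forms and nonlinear Schr\"odinger equations, Differential Integral Equations 11 (1998).
\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{SU} R. Schoen and K. Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, J. Differential Geom. 18 (1983).
\bibitem{So} A. Soyeur, The Cauchy problem for the Ishimori equations, J. Funct. Anal. 105 (1992).
\bibitem{Pre} Global well-posedness of non-integrable hyperbolic-elliptic Ishimori system in the critical Sobolev space, preprint, as cited in L. Tu and Y. Zhou, arXiv:2606.12926.
\end{thebibliography}

\end{document}
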